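\documentclass{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{The Lagrangian c-splitting conjecture and Hofer geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lagrangian c-splitting conjecture of Hu, Lalonde and Leclercq: over any base, a Hamiltonian family of weakly exact Lagrangians has the mod $2$ cohomology of a product. Over finite complexes we obtain an isomorphism of rings, and for spin Lagrangians also an additive splitting over the integers. For a monotone, or just rational, Lagrangian these statements can fail, but we show that they hold for all families inside a Hofer ball of explicit radius. This gives lower bounds for Hofer girth in every dimension.
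\end{abstract}
\maketitle

\section{Introduction}

A family of Hamiltonian isotopic Lagrangians sweeps out a fiber bundle, and one may ask how twisted this bundle can be. There is some flexibility: the oriented great circles of $S^2$ sweep out the non-trivial circle bundle $\mathbb{RP}^3\to S^2$. We show that, on the level of cohomology, twisting requires both discs of positive area and a definite amount of room in the Hofer metric.

Let $(M^{2n},\omega)$ be connected, and either closed or the completion of a compact symplectic manifold with convex boundary. Hamiltonians are compactly supported. Let $L\subset M$ be a closed connected Lagrangian, and set
$$\hbar=\inf\{\omega(A)\mid A\in\pi_2(M,L),\ \omega(A)>0\}\in[0,\infty].$$
Then $L$ is \textbf{\emph{weakly exact}} if $\hbar=\infty$, and \textbf{\emph{rational}} if $\hbar>0$. Monotone Lagrangians are rational.

A \textbf{\emph{Hamiltonian family}} over $B$ is a bundle of pairs
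$$(M,L)\hookrightarrow(P,\cL)\to B$$
whose structure group is $\{\phi\in\Ham(M)\mid\phi(L)=L\}$. We write $(P_b,L_b)$ for its fibers. Neither is this group assumed connected, nor $P$ trivial. For integer coefficients we use the following condition, which holds when $L$ is spin or relatively spin:
\begin{equation}\tag{S}\label{eq:S}
w_2(TL)\text{ vanishes on the image of }\partial:\pi_3(M,L)\to\pi_2(L).
\end{equation}

\begin{theorem}\label{thm:main}
Let $L$ be weakly exact, and let $(P,\cL)$ be a Hamiltonian family over a finite connected CW complex $B$.
\begin{enumerate}
\item There is an isomorphism of graded $H^*(B;\Z_2)$-algebras
$$H^*(B\times L;\Z_2)\cong H^*(\cL;\Z_2).$$
\item If \eqref{eq:S} holds, there is an isomorphism of graded $H^*(B;\Z)$-modules
$$H^*(B\times L;\Z)\cong H^*(\cL;\Z).$$
\end{enumerate}
Both isomorphisms commute with restriction to a fiber.
\end{theorem}

By exhaustion, $H_*(L;\Z_2)\to H_*(\cL;\Z_2)$ is then injective over any connected CW complex, so that the mod $2$ homology of $\cL$ splits additively. This is the Lagrangian c-splitting conjecture of Hu, Lalonde and Leclercq \cite{HLL}, a relative form of the splitting problem for Hamiltonian fibrations \cite{LMP,LM}. They proved the case $B=S^1$ using the relative Seidel morphism of \cite{HL}. Porcelli \cite{Porcelli} obtained the additive mod $2$ splitting for families in a fixed $M$ over spheres and tori. Under orientation hypotheses he also treated generalized homology theories over $S^1$.

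The diagonal in $M\times M$ gives a consequence in the absolute case.

\begin{corollary}\label{cor:absolute}
Let $M$ be closed, with $\omega|_{\pi_2(M)}=0$. For every Hamiltonian fibration $M\hookrightarrow P\to B$ over a finite connected complex, $H^*(P)\cong H^*(B\times M)$ as modules over $H^*(B)$ with $\Z$ coefficients, and as rings with $\Z_2$ coefficients.
\end{corollary}

For arbitrary closed fibers, additive splitting with torsion coefficients holds over $S^2$ \cite{AMS} and over stably rational projective bases, but it fails over general bases \cite{BPX}.

\subsection{Splitting and Hofer geometry}

Let $Lag(M,L)$ be the space of Lagrangians Hamiltonian isotopic to $L$. Its charts are given by graphs of exact forms in Weinstein neighborhoods. The length of a Hamiltonian isotopy is $\int(\max H_t-\min H_t)\,dt$, and this induces the Hofer metric on $Lag(M,L)$. A map $B\to Lag(M,L)$ determines a Hamiltonian family with $P=B\times M$.

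The injectivity radius conjecture of Lalonde and Savelyev \cite{LS} predicts, in its Lagrangian form, that small Hofer balls carry none of the topology of $Lag(M,L)$. We do not prove that conjecture, but we prove what it predicts for the cohomology of $\cL$.

\begin{theorem}\label{thm:hofer}
Let $L$ be rational, and let $B$ be a finite connected CW complex. If the image of a map $B\to Lag(M,L)$ lies in an open Hofer ball of radius
$$\frac{\hbar}{8n+4},$$
then both conclusions of Theorem \ref{thm:main} hold for the corresponding family.
\end{theorem}

The radius does not depend on $B$, and there is no condition on the lengths of paths inside the family.

Following Rauch \cite{Rauch}, the \textbf{\emph{girth}} of a map to $Lag(M,L)$ is the infimum of the Hofer diameters of the images of maps homotopic to it. Give the line in $\mathbb{CP}^n$ area $1$, and consider the linear family
$$\iota:SU(n+1)/SO(n+1)\to Lag(\mathbb{CP}^n,\mathbb{RP}^n),\qquad [g]\mapsto g\,\mathbb{RP}^n.$$

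\begin{corollary}\label{cor:girth}
Let $B$ be a finite connected complex with $H^1(B;\Z_2)=0$, and let $f:B\to SU(n+1)/SO(n+1)$ be non-zero on reduced mod $2$ cohomology. Then the girth of $\iota\circ f$ is at least $1/(16n+8)$.
\end{corollary}

For $n=1$, $\iota$ is the sphere of great circles studied in \cite{LS,Rauch,Savelyev}.

\subsection{The method}

Savelyev's quantum Maslov classes \cite{Savelyev} extend the relative Seidel morphism to families. They count discs whose boundary conditions follow a family of paths in the space of Lagrangians. We also count discs in families, and we control them by the area of a Hamiltonian connection, as in \cite{Savelyev}. The difficulty is that a family of based loops only probes $\cL$ over a suspension.

We therefore use discs $u$ in $(P_b,L_b)$, with $b$ ranging over $B$ itself. Evaluation at a boundary point maps their moduli space to $\cL$ with degree one. What is missing is a map to the fixed manifold $L$. Each local trivialization $\phi_i$ gives a local candidate $\phi_i^{-1}u(z_i)$, for a boundary point $z_i$. We choose the Hamiltonian term to be flat outside a bounded number of tiny holes, with a parallel frame equal to $\phi_i$ near $z_i$. In this frame $u$ is holomorphic and has too little energy to be far from constant. So the candidates nearly agree and can be averaged. The result is a correspondence between $L$ and $\cL$, which gives the splitting.

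Degree one evaluation maps from spaces of perturbed discs go back to Gromov \cite{Gromov} and Hofer \cite{Hofer}, and are central in \cite{Porcelli}. Working below the area threshold is an idea of Polterovich \cite{Polterovich} and Chekanov \cite{Chekanov}. The holes are produced by a variant of Thurston's fragmentation \cite{Thurston}. The analytic input is Gromov compactness, classical transversality, and gluing at one boundary node.

\begin{question}
In Theorem \ref{thm:main}, is $\cL\to B$ fiber homotopically trivial?
\end{question}

For tori the answer is yes, since the second part of the theorem provides a map $\cL\to T^n$ which is a homotopy equivalence on fibers.

\begin{question}
Does Theorem \ref{thm:hofer} hold, with some positive radius, when $\hbar=0$?
\end{question}

\section{Hamiltonian families and moduli spaces}

\subsection{Split families}

A \textbf{\emph{frame}} at $b$ is a symplectomorphism $M\to P_b$ obtained by composing an element of $\Ham(M)$ with a local trivialization. It is \textbf{\emph{adapted}} if it takes $L$ to $L_b$. On a product $L\times X$, let $\mathfrak o$ denote the orientation system of the first factor.

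\begin{definition}\label{def:split}
A Hamiltonian family over a finite connected complex is \textbf{\emph{split}} if the following holds, for some identification $L=L_b$ by an adapted frame.
\begin{enumerate}
\item[(a)] The restriction $H^*(\cL;\Z_2)\to H^*(L;\Z_2)$ has a right inverse which is a homomorphism of graded unital rings.
\item[(b)] If \eqref{eq:S} holds, the class of the diagonal in $H^n(L\times L;\mathfrak o)$ extends to a class $w\in H^n(L\times\cL;\mathfrak o)$.
\end{enumerate}
\end{definition}

Adapted frames can be transported along paths, so any point may serve as $b$. Hence pullbacks of split families are split.

\begin{lemma}\label{lem:split}
A split family satisfies both conclusions of Theorem \ref{thm:main}. A family which is split over the $2n$-skeleton of $B$ is split.
\end{lemma}

\begin{proof}
The first conclusion follows from (a)by the Leray--Hirsch theorem. For the second, let $p:L\times\cL\to\cL$ and $q:L\times\cL\to B\times L$ be the projections. The map $y\mapsto p_!(w\cup q^*y)$, where $p_!$ is integration over the fiber, is $H^*(B)$-linear and preserves degrees. It is defined over every pair of subcomplexes of $B$, compatibly with the long exact sequences. It is the identity over $b$, hence an isomorphism over every point, hence an isomorphism over $B$ by induction on cells.

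Restriction to the part over the $2n$-skeleton is bijective on cohomology in degrees at most $n$, and injective in degrees at most $2n$, for any local coefficients. So the classes in (a) and (b) extend uniquely, and the relations among their pairwise products persist.
\end{proof}

Up to homotopy, a finite connected complex is a retract of a closed connected manifold, namely the double of a regular neighborhood in Euclidean space. Over a manifold, a Hamiltonian family can be made smooth: first smooth $P$ as in \cite[Lemma 2.1]{LM}, then approximate $b\mapsto L_b$. Until Section \ref{sec:proofs} we assume that $B$ is a closed connected manifold, that the family is smooth, and that $\hbar>0$. Coefficients are $\Z_2$ unless stated otherwise.

\subsection{Moduli spaces and area}

Fix a smooth family $J_b$ of compatible almost complex structures on the fibers $P_b$. If $M$ is open, we take $P$ to be a product and $J_b$ to be cylindrical outside a compact convex domain containing all supports. By the maximum principle, all curves stay in this domain.

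Let $\Sigma=\R\times[0,1]$, with coordinates $(s,t)$, and identify $\Sigma\cup\{\pm\infty\}$ conformally with the closed disc $D$. A \textbf{\emph{Hamiltonian term}} is a smooth function $K$ on $\Sigma\times P$ with compact support in $\R\times(0,1)\times P$. We write $K_b(s,t)$ for the resulting function on $P_b$, and use the convention $\omega(X_K,\cdot)=-dK$. Set
$$\area(K)=\max_{b\in B}\int_\Sigma\max_{P_b}\bigl(-\partial_tK_b(s,t)\bigr)\,ds\,dt .$$
This is a non-negative, subadditive and positively homogeneous function of $K$.

Consider maps $u:(\Sigma,\partial\Sigma)\to(P_b,L_b)$ satisfying
\begin{equation}\label{eq:floer}
\partial_su-X_{K_b}(u)+J_b\,\partial_tu=0,\qquad e(u):=\int_\Sigma|\partial_tu|^2<\infty .
\end{equation}
By removal of singularities they extend smoothly to $D$. Since $|\partial_tu|^2=\omega(\partial_su-X_K,\partial_tu)$, integration in $t$ gives
\begin{equation}\label{eq:energy}
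e(u)=\int u^*\omega-\int_\Sigma(\partial_tK_b)(u)\,ds\,dt\le\int u^*\omega+\area(K).
\end{equation}
Let $\cM(K)$ be the space of pairs $(b,u)$ where $u$ solves \eqref{eq:floer} and $\int u^*\omega=0$. For $z\in\partial D$ we have the evaluation map $ev_z:\cM(K)\to\cL$. These maps are all homotopic, and we put $ev=ev_{(0,0)}$.

We call $K$ \textbf{\emph{regular}} if $\cM(K)$ is transversely cut out. It is then a manifold, whose dimension at $u$ is $\dim\cL$ plus the Maslov index of $u$.

\begin{lemma}\label{lem:moduli}
Suppose that $\area(K)<\hbar$.
\begin{enumerate}
\item $\cM(K)$ is compact.
\item An arbitrarily small perturbation, supported over any given non-empty open set $O\subset\R\times(0,1)$, makes $K$ regular and makes $ev_z$ transverse to a given smooth map to $\cL$.
\item If $K$ is regular, then $ev_!1=1\in H^*(\cL)$.
\end{enumerate}
The first two statements hold as well for paths of Hamiltonian terms, relative to regular endpoints.
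\end{lemma}

\begin{proof}
By \eqref{eq:energy} the energy is at most $\area(K)$. A sphere or disc bubble has energy at least $\hbar$. So there is no bubbling, and Gromov compactness gives (1).

For fixed $(b,u)$, varying $K$ over $O$ changes the left side of \eqref{eq:floer} by an arbitrary section of $u^*TP_b$ supported in $O$. Consider the linearized operator on sections vanishing at $z$. An element of its cokernel annihilating all these variations vanishes on $O$, and so everywhere by unique continuation. Thus the universal moduli space is a manifold on which $ev_z$ is a submersion, and (2) follows from the Sard--Smale theorem; see \cite[Chapters 3 and 8]{MS}.

By \eqref{eq:energy}, $\cM(0)=\cL$ consists of the constant maps, and these are regular. A small perturbation of the path $\tau K$, $\tau\in[0,1]$, gives a bordism over $\cL$ from $\cL$ to $\cM(K)$. This proves (3).
\end{proof}

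\subsection{Gluing}

For Hamiltonian terms $K^\pm$ set $K^R(s,t)=K^-(s,t)+K^+(s-R,t)$.

\begin{lemma}\label{lem:gluing}
Let $K^\pm$ be regular, with $\area(K^-)+\area(K^+)<\hbar$. Suppose that $ev_{+\infty}$ on $\cM(K^-)$ is transverse to $ev_{-\infty}$ on $\cM(K^+)$, and let $\mathcal F$ be their fiber product over $\cL$. For large $R$, the term $K^R$ is regular and there is a homeomorphism
$$\mathcal F\to\cM(K^R),\qquad(b,u^-,u^+)\mapsto(b_R,u_R).$$
As $R\to\infty$ we have $b_R\to b$, $u_R\to u^-$ and $u_R(\cdot+R,\cdot)\to u^+$ on compact subsets of $\Sigma$, uniformly over $\mathcal F$.
\end{lemma}

\begin{proof}
Take a sequence of elements of $\cM(K^R)$ with $R\to\infty$. The energies are bounded by a constant less than $\hbar$. So neither bubbles nor non-constant holomorphic strips in the neck can form, and a subsequence converges to a pair $u^\pm$ of solutions for $K^\pm$ with $u^-(+\infty)=u^+(-\infty)$. Their symplectic areas add up to zero. By \eqref{eq:energy} each area exceeds $-\hbar$, and so is non-negative. Hence both vanish, and the limit lies in $\mathcal F$.

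The rest is the standard gluing theorem for a transverse pair of discs meeting at one boundary point, including its uniqueness part; see \cite[Section 7.1]{FOOO} and \cite[Section 4]{BC}. The Hamiltonian term vanishes near the node, and $b$ is a finite dimensional parameter, so neither affects that theorem.
\end{proof}

\subsection{Maps with small holes}

Fix a Riemannian metric on $M$ and a compact set $M_0\supset L$.

\begin{lemma}\label{lem:holes}
Given $C,\eta>0$, $E<\hbar$ and $p\ge1$, the following holds for all sufficiently small $\epsilon>0$. Let $a<a'$, and let $Z\subset[a+1,a'-1]\times[0,1]$ have at most $p$ points. Let $v$ be a smooth map to $M_0$, defined on the complement of the open $\epsilon$-neighborhood of $Z$ in $[a-1/\epsilon,a'+1/\epsilon]\times[0,1]$. Suppose that $v(s,t)\in L$ for $t=0,1$, and that
\begin{equation}\label{eq:qc}
|dv|^2\le C\,\omega(\partial_sv,\partial_tv),\qquad\int v^*\omega\le E.
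\end{equation}
Then the distance from $v(a,0)$ to $v(a',0)$ is less than $\eta$.
\end{lemma}

\begin{proof}
We write $o(1)$ for quantities tending to $0$ with $\epsilon$, uniformly in $a,a',Z,v$.

\emph{Short cuts.} Since $\int|dv|^2\le CE$, there are $s_-\in[a-1/\epsilon,a]$ and $s_+\in[a',a'+1/\epsilon]$ such that the arcs $v(s_\pm,\cdot)$ have length at most $\sqrt{CE\epsilon}$. Let $\ell(r)$ be the length of $v$ on the set of points at distance exactly $r$ from $Z$. That set has length at most $2\pi pr$. So the Cauchy--Schwarz inequality and the coarea formula give
$$\int_\epsilon^{1/(4p)}\ell(r)^2\,\frac{dr}{r}\le2\pi pCE .$$
Choose $r\in(\epsilon,1/(4p))$ with $\ell(r)=o(1)$. By avoiding finitely many values, we arrange that the circles of radius $r$ about the points of $Z$, together with the lines $t=0,1$, have no tangencies or triple points.

Remove the open discs of radius $r$ about the points of $Z$ from $[s_-,s_+]\times[0,1]$. Each component of their union has diameter less than $1/2$, so none meets both lines. Hence one component $\Sigma'$ of what remains contains both vertical sides, as well as $(a,0)$ and $(a',0)$. It is a compact planar surface. The part of its boundary off the lines $t=0,1$ consists of at most $p+2$ circles and arcs, which we call cuts. The image of each cut has length $o(1)$, and the arcs have their endpoints mapped to $L$.

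\emph{Small area.} Cap each of these short loops by a small disc, and each short arc by a small half disc whose other side lies in $L$. The caps have area $o(1)$. We obtain a disc with boundary on $L$, of area
$$\int_{\Sigma'}v^*\omega+o(1)\le E+o(1)<\hbar.$$
By the definition of $\hbar$ this area is at most $0$. Therefore $\int_{\Sigma'}v^*\omega=o(1)$.

\emph{Small diameter.} This is the usual monotonicity argument, cf.\ \cite{Sikorav}. Let $x\in v(\Sigma')$ have distance more than $\varrho$ from the images of the cuts, where $\varrho$ is less than a small constant depending only on $(M_0,L)$. For $\rho\le\varrho$, let $A(\rho)$ be the integral of $v^*\omega$ over the part of $\Sigma'$ mapped to the ball of radius $\rho$ about $x$. Let $\lambda(\rho)$ be the length of $v$ on the preimage of the boundary sphere. As $\Sigma'$ is connected, $A(\rho)>0$. The local isoperimetric inequality, for loops and for arcs ending on $L$, gives $A\le c\lambda^2$. The coarea formula and \eqref{eq:qc} give $\lambda\le CA'$. Both hold almost everywhere, so $A(\varrho)\ge c'\varrho^2$ for a uniform $c'>0$. Thus $\varrho=o(1)$.

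The connected set $v(\Sigma')$ is now covered by $p+2$ sets of diameter $o(1)$. So its diameter is $o(1)$.
\end{proof}

\section{The splitting morphism}

\subsection{Frame systems}

A smooth path of frames $g(s)$ at $b$ is generated by functions $G(s)$ on $P_b$, in the sense that $\partial_sg=X_G\circ g$. We normalize $G$ to have mean zero, or compact support if $M$ is open. The length of the path is $\int(\max G-\min G)\,ds$.

\begin{definition}\label{def:frames}
A \textbf{\emph{frame system}} consists of the following.
\begin{enumerate}
\item A smooth partition of unity $\rho_1,\dots,\rho_m$ on $B$, and smooth families of adapted frames $\phi_i(b)$, defined for $b$ near $\supp\rho_i$.
\item A smooth partition of unity $\sigma_1,\dots,\sigma_l$ on $B$, and smooth families of frames $g_j(b,s)$, defined for $b$ near $\supp\sigma_j$ and $s\in\R$.
\end{enumerate}
We require that $g_j(b,s)=g_j(b,0)$ for $s\notin(0,2m+1)$, and that
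$$g_j(b,s)=\phi_i(b)\quad\text{for }s\in[2i-1,2i],\ b\in\supp\rho_i\cap\supp\sigma_j .$$
The \textbf{\emph{length}} of the system is the supremum over $b$ of the total length of the paths $g_j(b,\cdot)$ with $b\in\supp\sigma_j$.
\end{definition}

The frames $g_j$ need not be adapted. The aim of this section is the following.

\begin{proposition}\label{prop:main}
A Hamiltonian family with a frame system of length $\Lambda<\hbar/2$ is split.
\end{proposition}

Fix such a system, and a number $E$ with $2\Lambda<E<\hbar$.

\subsection{Concentrating the curvature}

Let $\theta:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. For a small $\delta>0$, define diffeomorphisms of $\R$ by
$$S_b(s)=\delta s+\delta^{-1}\sum_i\rho_i(b)\,\theta(s-2i+1).$$
They take $[0,2m+1]$ to $[0,T]$, where $T=(2m+1)\delta+\delta^{-1}$.

For $b\in\supp\rho_i$ we call $N_i(b)=S_b([2i-1,2i])$ a \textbf{\emph{neck}}. Its length is $\delta+\rho_i(b)/\delta$. The complement of the necks in $[0,T]$ consists of at most $m+1$ intervals, called \textbf{\emph{gaps}}, of total length at most $(2m+1)\delta$.

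In the other direction, put $t_j(b)=\sigma_1(b)+\dots+\sigma_j(b)$, with $t_0=0$, and
$$\beta_j(b,t)=\theta\Bigl(\frac{t-t_{j-1}(b)}{\delta}\Bigr)\,\theta\Bigl(\frac{t_j(b)-t}{\delta}\Bigr).$$
This function is supported in $(t_{j-1},t_j)$ and vanishes identically if $\sigma_j(b)\le\delta$. It equals $1$ on the possibly empty \textbf{\emph{band}} $[t_{j-1}+\delta,t_j-\delta]$.

Let $h_j(b,s)=g_j(b,S_b^{-1}(s))$, and let $G_j(b,s)$ generate this path. Define the Hamiltonian term
$$H_b(s,t)=\sum_j\beta_j(b,t)\,G_j(b,s).$$
It is smooth and supported in $0\le s\le T$. Each $\beta_j$ is the product of a non-decreasing and a non-increasing function with values in $[0,1]$. So the positive and negative parts of $\partial_t\beta_j$ each have integral at most $1$. As length is invariant under reparametrization,
\begin{equation}\label{eq:areaH}
\area(H)\le\Lambda\quad\text{for every }\delta .
\end{equation}

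A Hamiltonian term $K$ is \textbf{\emph{admissible}} if $\area(K)<E$ and $K=H$ for $s\in[0,T]$. It is \textbf{\emph{doubly admissible}} if in addition $K(s+T,t)=H(s,t)$ for $s\in[0,T]$.

Call an index $i$ \textbf{\emph{long}} at $b$ if $\rho_i(b)>1/(2m)$. At each $b$ some index is long. For such $i$, let $a_i(b)$ be the midpoint of $N_i(b)$. For $(b,u)\in\cM(K)$ define points of $L$ by
$$x_i(b,u)=\phi_i(b)^{-1}\,u(a_i(b),0),\qquad x_i'(b,u)=\phi_i(b)^{-1}\,u(a_i(b)+T,0).$$

\begin{lemma}\label{lem:close}
Given $\eta>0$, the following holds for all sufficiently small $\delta$. If $K$ is admissible and $(b,u)\in\cM(K)$, then the points $x_i(b,u)$, for $i$ long at $b$, are pairwise within distance $\eta$. If $K$ is doubly admissible, the same is true of the points $x_i(b,u)$ and $x_i'(b,u)$ taken together.
\end{lemma}

\begin{proof}
Let $i<i'$ be long. Let $Z$ consist of the points $(c,t_j(b))$, where $0\le j\le l$ and $c$ is the left endpoint of a gap between $N_i(b)$ and $N_{i'}(b)$. The number of these points is bounded in terms of $m$ and $l$.

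Put $\epsilon=8m\delta$. A long neck has length at least $1/(2m\delta)=4/\epsilon$. Therefore the rectangle
$$Q=[a_i-1/\epsilon,a_{i'}+1/\epsilon]\times[0,1]$$
begins inside $N_i(b)$ and ends inside $N_{i'}(b)$. For small $\delta$ we also have $Z\subset[a_i+1,a_{i'}-1]\times[0,1]$.

Let $Q'$ be the complement in $Q$ of the open $\epsilon$-neighborhood of $Z$. For $(s,t)\in Q'$, either $s$ is interior to a neck or $t$ is interior to a band. Indeed, otherwise $(s,t)$ is within $(2m+2)\delta<\epsilon$ of $Z$. Define frames on $Q'$ by
$$h(s,t)=\begin{cases}\phi_k(b)&\text{if $s$ lies in the neck $N_k(b)$},\\ h_j(b,s)&\text{if $t$ lies in the $j$-th band}.\end{cases}$$
By Definition \ref{def:frames} the two formulas agree where both apply, so $h$ is smooth. On necks $H=0$, and on the $j$-th band $H=G_j$. Hence throughout $Q'$,
$$\partial_sh=X_H\circ h,\qquad\partial_th=0 .$$
It follows that $v(s,t)=h(s,t)^{-1}u(s,t)$ satisfies
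$$\partial_sv+(h^*J_b)\,\partial_tv=0,\qquad\int_{Q'}v^*\omega\le e(u)<E .$$

The structures $h^*J_b$ are of the form $\phi_k(b)^*J_b$ or $g_j(b,s')^*J_b$. They therefore lie in a compact set of compatible structures which is independent of $\delta$. So \eqref{eq:qc} holds with $C$ independent of $\delta$. No band contains $t=0$ or $t=1$, and on necks $h$ is adapted. Thus $v(s,t)\in L$ for $t=0,1$. Since $v(a_i,0)=x_i$ and $v(a_{i'},0)=x_{i'}$, Lemma \ref{lem:holes} gives the first assertion.

For the second, repeat the necks, the gaps and the paths $h_j$ on $[T,2T]$. The paths concatenate smoothly, because $h_j(b,s)$ takes a single value for $s\notin(0,T)$. The same argument now applies on $[0,2T]$, with twice the bound on the size of $Z$.
\end{proof}

\subsection{Definition of the morphism}

Embed $L$ in a Euclidean space, and let $\pi$ be the retraction of a tubular neighborhood onto $L$. Choose $\eta$ so that this neighborhood contains the convex hull of every subset of $L$ of diameter at most $\eta$. Then fix $\delta$ as in Lemma \ref{lem:close}.

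Let $\lambda_i$ be a smooth partition of unity on $B$ with $\supp\lambda_i\subset\{\rho_i>1/(2m)\}$. For admissible $K$ define
$$\kappa:\cM(K)\to L,\qquad\kappa(b,u)=\pi\Bigl(\sum_i\lambda_i(b)\,x_i(b,u)\Bigr).$$
By \eqref{eq:areaH} and Lemma \ref{lem:moduli}, perturbing $H$ outside $[0,T]\times[0,1]$ gives a regular admissible $K$. We define
\begin{equation}\label{eq:Phi}
\Phi:H^*(L)\to H^*(\cL),\qquad\Phi(x)=ev_!\,\kappa^*x .
\end{equation}
Admissible terms form a convex set. A generic path in this set gives a compact bordism over $L\times\cL$, so $\Phi$ does not depend on $K$. By Lemma \ref{lem:moduli}, $\Phi(1)=1$. The components of $\cM(K)$ may have different dimensions, so $\Phi$ need not preserve degrees.

\begin{lemma}\label{lem:section}
$\Phi$ is right inverse to restriction to a fiber.
\end{lemma}

\begin{proof}
Let $b$ be a regular value of $\cM(K)\to B$, with preimage $\cM_b$, and let $i$ be long at $b$. On $\cM_b$ the map $\kappa$ is homotopic to $x_i$, by a straight line homotopy followed by $\pi$. Moving the evaluation point along the boundary, we get
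\begin{equation}\label{eq:fiber}
\kappa|_{\cM_b}\simeq\phi_i(b)^{-1}\circ ev|_{\cM_b}.
\end{equation}
Identify $L$ with $L_b$ by $\phi_i(b)$. Since $ev$ is transverse to $L_b$, base change and the projection formula give
$$\Phi(x)|_{L_b}=x\cup(ev_!1)|_{L_b}=x.\qedhere$$
\end{proof}

\subsection{Multiplicative structure}

\begin{lemma}\label{lem:mult}
$\Phi(xy)=\Phi(x)\Phi(y)$.
\end{lemma}

\begin{proof}
Let $K^-$ be a small perturbation of $H$ over $s<0$, and let $K^+$ be a small perturbation of $H$ over $s>T$. We choose them so that the hypotheses of Lemma \ref{lem:gluing} hold, with $\area(K^-)+\area(K^+)<E$.

For every $R\ge T$, both $K^R$ and its translate $K^R(\cdot+R,\cdot)$ are admissible. So we have two maps $\cM(K^R)\to L$:
$$\kappa_1(b,u)=\kappa(b,u),\qquad\kappa_2(b,u)=\kappa\bigl(b,u(\cdot+R,\cdot)\bigr).$$
After a small generic perturbation over $s<0$, we obtain a class
$$\Pi(x,y)=ev_!(\kappa_1^*x\cup\kappa_2^*y)\in H^*(\cL).$$
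Varying $R$ in a compact interval gives a compact bordism over $L\times L\times\cL$. So $\Pi(x,y)$ is independent of $R$.

For large $R$, Lemma \ref{lem:gluing} identifies $\cM(K^R)$ with the transverse fiber product $\cM(K^-)\times_\cL\cM(K^+)$. Up to homotopy, $\kappa_1$ and $\kappa_2$ become the maps $\kappa$ of the two factors, and $ev$ becomes evaluation at the node. Therefore
$$\Pi(x,y)=\Phi(x)\Phi(y).$$

For $R=T$ the Hamiltonian term is doubly admissible. By Lemma \ref{lem:close}, $\kappa_1$ is then homotopic to $\kappa_2$. Hence $\Pi(x,y)=\Pi(xy,1)=\Phi(xy)\Phi(1)=\Phi(xy)$.
\end{proof}

If discs of zero area have Maslov index zero, as in the monotone case, then $\Phi$ preserves degrees, and part (a) of Definition \ref{def:split} is proved. In general we correct $\Phi$ algebraically.

\begin{lemma}\label{lem:graded}
The restriction $H^*(\cL)\to H^*(L)$ has a right inverse which is a homomorphism of graded unital rings.
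\end{lemma}

\begin{proof}
Let $\F$ be the field with $2^a$ elements, where $a$ is odd and $2^a-1>\dim\cL$. Let $\mathcal S$ be the set of unital $\F$-algebra homomorphisms $H^*(L;\F)\to H^*(\cL;\F)$, not necessarily graded, which are right inverse to restriction. It contains $\Phi\otimes\F$.

Restriction is onto, so by the Leray--Hirsch theorem $H^*(\cL;\F)$ is free over $H^*(B;\F)$. Its reduction modulo the nilpotent ideal $I=H^{>0}(B;\F)$ is $H^*(L;\F)$. By Nakayama's lemma, each element of $\mathcal S$ extends to an isomorphism
$$H^*(B;\F)\otimes H^*(L;\F)\to H^*(\cL;\F).$$
Let $U$ be the group of $H^*(B;\F)$-algebra automorphisms of $H^*(\cL;\F)$ which are the identity modulo $I$. By the above, $U$ acts transitively on $\mathcal S$. It is finite and consists of unipotent elements, so it is a $2$-group.

The group $\Gamma=\F^\times\rtimes\operatorname{Gal}(\F/\Z_2)$ has odd order. It acts on all these cohomology rings, with $c\in\F^\times$ acting by $c^d$ in degree $d$, and the Galois group acting on coefficients. So it acts compatibly on $U$ and $\mathcal S$, by conjugation. Glauberman's lemma \cite[Lemma 3.24]{Isaacs} says that, for such compatible actions with $U$ transitive, solvable, and of order prime to $|\Gamma|$, there is a $\Gamma$-fixed point in $\mathcal S$. This element preserves degrees modulo $2^a-1$, hence preserves degrees. Being Galois invariant, it is defined over $\Z_2$.
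\end{proof}

\subsection{Integer coefficients}

\begin{proof}[Proof of Proposition \ref{prop:main}]
It remains to verify part (b) of Definition \ref{def:split}, so assume \eqref{eq:S}. Let $K$ be regular and admissible. Let $\cM^0\subset\cM(K)$ be the union of the components consisting of discs which are null-homotopic in $(P_b,L_b)$. It is a closed manifold of dimension $\dim\cL$.

By Lemma \ref{lem:orient}, the map $ev:\cM^0\to\cL$ is oriented, and so is the corresponding part of the bordism to $\cM(0)=\cL$ in Lemma \ref{lem:moduli}. Thus $ev_!1=1\in H^0(\cL;\Z)$. The orientation of $ev$ also defines the class
$$w=(\kappa,ev)_!1\in H^n(L\times\cL;\mathfrak o).$$
Take $b$ as in Lemma \ref{lem:section}. By \eqref{eq:fiber}, the map $(\kappa,ev)$ over $b$ is homotopic to $ev$ followed by the diagonal embedding $\Delta:L\to L\times L$. So $w$ restricts on $L\times L_b$ to $\Delta_!ev_!1=\Delta_!1$, as required.
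\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:split} and the paragraph following it, it suffices to show that a smooth family over a closed connected manifold is split. Since $\hbar=\infty$, Proposition \ref{prop:main} only requires the existence of some frame system.

Choose $\rho_i$ and $\phi_i$ using local trivializations. Given $b^*\in B$, let $I=\{i\mid b^*\in\supp\rho_i\}$. Take a ball $V$ around $b^*$ on which the $\phi_i$ with $i\in I$ are defined, and which misses $\supp\rho_i$ for $i\notin I$. Since $V$ is contractible and $\Ham(M)$ is connected, any two smooth families of frames over $V$ are smoothly homotopic. Concatenating such homotopies gives a family of loops of frames $g(b,s)$, $b\in V$, which is constant in $s$ outside $(0,2m+1)$, and equals $\phi_i(b)$ on $[2i-1,2i]$ for $i\in I$. Finitely many such balls cover $B$, and we take the $\sigma_j$ subordinate to them.
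\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hofer}]
Applying a Hamiltonian diffeomorphism, we may assume that the ball is centered at $L$. Write $r=\hbar/(8n+4)$ for its radius, and set $m=2n+1$. By Lemma \ref{lem:split}, it suffices to show that the family is split when the base is a finite connected simplicial complex $B_0$ of dimension at most $2n$.

Each Lagrangian in the ball has a neighborhood $O\subset Lag(M,L)$ with the following property. There are Hamiltonian isotopies of length less than $r$, starting at the identity and taking $L$ to $L'$, which depend smoothly on $L'\in O$. To construct them, follow one such isotopy by the small isotopies given by a Weinstein chart.

Subdivide $B_0$ so that every closed star is mapped into one such $O$, and pass to the barycentric subdivision. The open stars of the barycenters of simplices of a given dimension are disjoint. So $B_0$ is covered by $m$ open sets, each a finite disjoint union of open pieces, with the closure of each piece mapped into one of the sets $O$.

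Pull back this cover, and the map, to a closed connected manifold $B$ retracting onto $B_0$. Replace the map by a close smooth approximation. We obtain an open cover $U_1,\dots,U_m$ of $B$, and smooth families of Hamiltonian isotopies $\phi_i^\tau(b)$, for $b\in U_i$ and $\tau\in[0,1]$. They have length less than $r$, and satisfy $\phi_i^0(b)=\mathrm{id}$ and $\phi_i^1(b)(L)=L_b$.

Let $\rho_i$ be subordinate to $U_i$, and put $\phi_i=\phi_i^1$. Let $\chi_i:B\to[0,1]$ be smooth, supported in $U_i$ and equal to $1$ on $\supp\rho_i$. Let $\zeta:\R\to[0,1]$ be smooth, supported in $(-3/2,1/2)$, equal to $1$ on $[-1,0]$, and monotone on either side of this interval. Take $l=1$ and $\sigma_1=1$, and set
$$g_1(b,s)=\phi_i^{\,\chi_i(b)\zeta(s-2i)}(b)\quad\text{for }b\in U_i,\ s\in[2i-\tfrac32,2i+\tfrac12],$$
with $g_1=\mathrm{id}$ elsewhere. This is a frame system. Each isotopy is traversed at most once in each direction, so its length is less than $2mr=\hbar/2$. By Proposition \ref{prop:main} the family is split over $B$, and hence over $B_0$.
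\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:absolute}]
The diagonal $\Delta\subset(M\times M,\omega\oplus-\omega)$ is weakly exact. It is a retract of $M\times M$, so the boundary map in \eqref{eq:S} is zero. The fiber product $P\times_BP$, with its fiberwise diagonal, is a Hamiltonian family with $\cL=P$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:girth}]
Here $\hbar=1/2$. The bundle $\cL$ is the projectivization of $f^*V$, where $V$ is the real vector bundle with fiber $g\,\R^{n+1}$ over $[g]$. Thus
$$H^*(\cL)=H^*(B)[x]\Big/\Bigl(\sum_kw_k(f^*V)\,x^{n+1-k}\Bigr),$$
and $x$ is the only non-zero class of degree one.

Suppose that the girth is less than $1/(16n+8)$. Then $\iota\circ f$ is homotopic to a map into an open ball of this radius. By Theorem \ref{thm:hofer}, $x^{n+1}=0$, and so $w_k(f^*V)=0$ for all $k>0$. But the classes $w_k(V)$ generate the mod $2$ cohomology ring of $SU(n+1)/SO(n+1)$, see \cite[Chapter III, Section 6]{MT}. This contradicts the assumption on $f$.
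\end{proof}

\appendix
\section{On orientations}

Let $\mathcal X$ be the space of pairs $(b,u)$, where $u:(D,\partial D)\to(P_b,L_b)$ is smooth and null-homotopic. The real linear Cauchy--Riemann operators on $(u^*TP_b,u^*TL_b)$ form a convex set, so their determinant lines define a real line bundle $\det$ on $\mathcal X$. On the part of a regular moduli space lying in $\mathcal X$, the top exterior power of the tangent bundle is $\det\otimes\Lambda^{top}TB$. The same holds for the bordisms, with an extra trivial factor.

At a constant map with value $x$, the standard operator is onto, with kernel $T_xL_b$. So over the constants $\det\cong\Lambda^nT^{vert}\cL$.

\begin{lemma}\label{lem:orient}
If \eqref{eq:S} holds, this isomorphism extends to an isomorphism $\det\cong ev^*\Lambda^nT^{vert}\cL$ over $\mathcal X$.
\end{lemma}

\begin{proof}
The map $ev:\mathcal X\to\cL$ is a fibration with connected fibers, and the constants form a section. So it suffices to show that $\det$ is orientable along a loop in one fiber, based at the constant map. Such a loop factors through a map $F:(D^3,S^2)\to(M,L)$.

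By \eqref{eq:S} the bundle $F^*TL$ on $S^2$ is stably trivial. The induced stable complex trivialization of $F^*TM$ over $S^2$ extends to $D^3$, because $\pi_2(U)=0$. So, after adding a constant summand, our loop of bundle pairs is isomorphic to the constant loop at the trivial pair. Its determinant line is therefore orientable.
\end{proof}

\end{document}
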